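\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\CG}{\mathcal{C}}
\newcommand{\CB}{\mathcal{CB}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}
\title[Rigidity of the compression body graph]
{Quasi-isometric rigidity of the compression body graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry of the compression body graph of a closed surface of genus $g\geq 2$ is at bounded distance from a mapping class. The main step is to show that the limit set of a handlebody does not locally separate the space of ending laminations. As a consequence, the Gromov boundary of the compression body graph is path connected and locally path connected.
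\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\geq 2$. By a \emph{curve} we mean the isotopy class of an essential simple closed curve on $S$. The \emph{curve graph} $\CG=\CG(S)$ has the curves as vertices, with edges between disjoint curves. It is hyperbolic \cite{MM99}, and the extended mapping class group $\Mod(S)$ acts on it.

A \emph{compression body} with exterior boundary $S$ is obtained from $S\times[0,1]$ by attaching two-handles to $S\times\{0\}$ and filling all resulting boundary spheres with balls. It is \emph{non-trivial} if some curve on $S=S\times\{1\}$ bounds a disc in it. Such curves are called \emph{meridians}. It is a \emph{handlebody} if $S$ is its entire boundary. Two compression bodies are identified if the identity of $S$ extends to a homeomorphism between them.

\begin{defi}
The vertices of the \emph{compression body graph} $\CB(S)$ are the non-trivial compression bodies with exterior boundary $S$. Two of them span an edge if one embeds into the other by a map which is the identity on $S$.
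\end{defi}

Biringer and Vlamis \cite{BV17} introduced this graph and proved that each of its simplicial automorphisms is induced by a mapping class. It is quasi-isometric to the \emph{handlebody graph} of Maher and Schleimer, in which two handlebodies are adjacent if they form a reducible Heegaard splitting. Maher and Schleimer \cite{MS21} showed that these graphs are hyperbolic and of infinite diameter.

For the curve graph, rigidity persists at large scale. Rafi and Schleimer \cite{RS11} proved that its quasi-isometries are close to mapping classes, using connectivity of its Gromov boundary \cite{LS09,G09}. To our knowledge the corresponding problem for $\CB(S)$ has remained open, and it was not even known whether $\CB(S)$ is a quasi-tree. We solve the problem in every genus.

\begin{theo}\label{rigid}
Let $S,S'$ be closed oriented surfaces of genus at least two. Every quasi-isometry $\CB(S)\to\CB(S')$ is at bounded distance from a map induced by a homeomorphism $S\to S'$. The bound only depends on the genus and on the quasi-isometry constants.
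\end{theo}

Thus the quasi-isometry type of $\CB(S)$ determines the genus. The quasi-isometry group of $\CB(S)$ is $\Mod(S)$ for $g\geq 3$, and it is the quotient of $\Mod(S)$ by the hyperelliptic involution for $g=2$. We also find that $\CB(S)$ is not quasi-isometric to the curve graph of a closed surface.

Most of the work concerns the Gromov boundary. The boundary of $\CG$ is the space $\EL$ of minimal filling geodesic laminations, or \emph{ending laminations} \cite{K99,H06}. For a handlebody $V$ let $\Lambda(V)\subset\EL$ be the set of limit points of its meridians. By \cite{MS21,DT17}, the boundary of $\CB(S)$ is homeomorphic to
\[\cE=\EL-\bigcup_V\Lambda(V),\]
where $V$ ranges over the countably many handlebodies with boundary $S$. The set which is removed is dense. The limit set of a handlebody in the sphere of projective measured laminations is nowhere dense \cite{M86} and has measure zero \cite{Ke90,Ga11}, but neither property prevents it from separating.

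\begin{theo}\label{nonsep}
Let $V$ be a handlebody with boundary $S$. For every non-empty connected open set $O\subset\EL$, the set $O-\Lambda(V)$ is non-empty and connected.
\end{theo}

Gabai's theorem \cite{G09} and a Baire category argument then yield

\begin{theo}\label{boundary}
The Gromov boundary of $\CB(S)$ is path connected and locally path connected. The graph $\CB(S)$ has one end. In particular, it is not a quasi-tree.
\end{theo}

The passage from the boundary to rigidity works for a larger class of graphs.

\begin{defi}\label{electrification}
An \emph{electrified curve graph} of $S$ is a hyperbolic graph $X$ which is obtained from $\CG(S)$ by adding a $\Mod(S)$-invariant set of edges and has the following property. For some $k>0$, a geodesic of $\CG(S)$ and a geodesic of $X$ with the same endpoints have Hausdorff distance at most $k$ in $X$.
\end{defi}

\begin{theo}\label{general}
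Let $X,X'$ be electrified curve graphs of $S,S'$ whose Gromov boundaries are connected and contain more than one point. Every quasi-isometry $X\to X'$ is at bounded distance from a map induced by a homeomorphism $S\to S'$. The bound only depends on $X,X'$ and the quasi-isometry constants.
\end{theo}

For Theorem \ref{general} we follow the strategy of \cite{RS11}: paths which avoid large balls bound subsurface projections, and this promotes a quasi-isometry of $X$ to a quasi-isometry of the mapping class group.

Section 2 adapts a construction of Gabai to reduce questions about connectivity in $\EL$ to questions about open sets of measured laminations. In Section 3 we show that among laminations in good position with respect to a pants decomposition by meridians, the set to be avoided has codimension at least two. Section 4 contains the proof of Theorem \ref{nonsep} and the topological statement needed for Theorem \ref{boundary}. The remaining results are proved in Section 5.

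\section{Almost filling laminations}

The purpose of this section is to produce connected sets of ending laminations which cross all members of a given compact family of laminations.

Fix a hyperbolic metric on $S$ and represent curves by geodesics. Let $\cL$ be the compact space of geodesic laminations with the Hausdorff topology. We regard laminations as subsets of the projectivized tangent bundle. Two laminations \emph{cross} if they have a transverse intersection. A lamination which does not cross $\zeta\in\EL$ is the union of $\zeta$ with finitely many diagonals of its complementary polygons.

Let $\ML$ be the space of non-zero measured geodesic laminations. It is a manifold of dimension $N=6g-6$; see \cite{PH92} for this and for Dehn--Thurston coordinates. We write $\iota$ for the intersection form and $T_c$ for the Dehn twist about $c$. Put $\Vert\lambda\Vert=\sum_j\iota(\lambda,x_j)$, where the $x_j$ form a fixed finite filling collection of curves. The set $\{\Vert\lambda\Vert=1\}$ is compact. For $\zeta\in\EL$ let $\Delta(\zeta)\subset\ML$ be the cone of transverse measures on $\zeta$. Its elements are called \emph{filling}. If $\mu\in\Delta(\zeta)$ and $\iota(\mu,\lambda)=0$ then $\lambda\in\Delta(\zeta)$.

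We use the following description of the topology of $\CG\cup\EL$ \cite{K99,H06}. A sequence of curves or of ending laminations converges to $\zeta\in\EL$ if and only if each of its accumulation points in $\cL$ contains $\zeta$. Equivalently, transverse measures of norm one on its terms accumulate only in $\Delta(\zeta)$. In particular, the support of a filling measured lamination is a continuous function with values in $\EL$.

For a curve $c$ let $B_c=\{\lambda\in\ML\mid\iota(\lambda,c)=0\}$. Let $\cA$ be the set of \emph{almost filling} measured laminations, that is, those contained in at most one of the sets $B_c$. An element $\lambda\in\cA\cap B_b$ is the sum of $tb$ for some $t\geq0$ and of one minimal filling measured lamination in each component of $S-b$. Let $\lambda^\circ$ be the support of $\lambda-tb$. Its complement consists of ideal polygons and of one annulus with spikes whose core is $b$. If $\lambda$ is filling then $\lambda^\circ$ denotes its support. In either case $\lambda^\circ$ has no isolated leaves.

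Three results of Gabai will be used \cite[Theorem 0.1, Section 2 and Proposition 3.2]{G09}.
\begin{enumerate}
\item[(G1)] $\EL$ is connected and locally path connected.
\item[(G2)] A path in $\ML$ with filling endpoints can be uniformly approximated by paths in $\cA$ with the same endpoints.
\item[(G3)] If $\lambda_n\to\lambda$ in $\ML$ and $\epsilon>0$, then for large $n$ the support of $\lambda$ lies in the $\epsilon$-neighborhood of the support of $\lambda_n$. If moreover $\lambda_n,\lambda\in\cA$, the same holds for $\lambda^\circ$ and $\lambda_n^\circ$.
\end{enumerate}

For $\nu\in\cL$ let $\cO(\nu,\epsilon)$ be the set of laminations whose open $\epsilon$-neighborhood contains $\nu$. Call $\cO\subset\cL$ \emph{robust} if for each $\nu\in\cO$ it contains some $\cO(\nu,\epsilon)$. The sets $\cO(\nu,\epsilon)$ are robust, and so are unions and finite intersections of robust sets. For robust $\cO$ define the open cone
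\[W(\cO)=\ML-\overline{\{\lambda\in\cA\mid\lambda^\circ\notin\cO\}}.\]
By (G3), a point $\lambda\in\cA$ belongs to $W(\cO)$ if and only if $\lambda^\circ\in\cO$.

The next lemma uses the escape rays of \cite{G09}.

\begin{lemma}\label{escape}
If $\cO$ is robust, $U$ is a component of $W(\cO)$ and $c$ is a curve, then $U-B_c$ is connected.
\end{lemma}
\begin{proof}
Dehn--Thurston coordinates for a pants decomposition containing $c$ identify $\ML\cup\{0\}$ with $\mathbb{R}^2\times\mathbb{R}^{N-2}$ in such a way that $B_c\cup\{0\}$ is the half-hyperplane $[0,\infty)\times\{0\}\times\mathbb{R}^{N-2}$. On $B_c$ the first coordinate is the weight of $c$.

Filling laminations are dense, so it suffices to connect two filling points of $U$ in $U-B_c$. By (G2) they are joined by a path $\gamma\subset U\cap\cA$. Let $\lambda\in\gamma\cap B_c$ give weight $t$ to $c$. Decreasing this weight to zero does not change $\lambda^\circ$, and hence traces out a segment in $U$. Thus $U$ contains a neighborhood $Q$ of $\lambda$ which is the product of $(-\epsilon,t+\epsilon)\times(-\epsilon,\epsilon)$ with a ball. The set $Q-B_c$ is connected. Points of $\gamma-B_c$ have ball neighborhoods in $U-B_c$. Cover $\gamma$ by a finite chain of these neighborhoods. Since $B_c$ is nowhere dense, consecutive members of the chain intersect outside $B_c$.
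\end{proof}

For a compact set $\cF\subset\cL$ let $\cO_n(\cF)$ be the set of all $\nu\in\cL$ such that every element of $\cF$ has a leaf which crosses $\nu$ in at least $n$ points. Transverse intersections persist under perturbation and $\cF$ is compact, so $\cO_n(\cF)$ is robust. Abbreviate $W(\cF)=W(\cO_1(\cF))$, and note that $W(\cF\cup\cF')=W(\cF)\cap W(\cF')$.

\begin{proposition}\label{continuum}
Let $\cF\subset\cL$ be compact. If two filling measured laminations lie in the same component of $W(\cF)$, then their supports lie in a connected subset of $\EL\cap\cO_1(\cF)$.
\end{proposition}
\begin{proof}
Enumerate the curves as $c_1,c_2,\dots$ and put $\cF_n=\cF\cup\{c_1,\dots,c_n\}$. Starting with $\cQ_0=\cO_1(\cF)$, we construct robust sets $\cQ_n$ with
\[\overline{\cQ_n}\subset\cQ_{n-1}\cap\cO_n(\cF_n)\]
and paths $\gamma_n\subset W(\cQ_n)\cap\cA$ which join the two given points.

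Suppose that these points lie in one component of $W(\cQ_{n-1})$. By Lemma \ref{escape} and (G2) they are joined by a path $\gamma_n$ in $(W(\cQ_{n-1})-B_{c_n})\cap\cA$. For $\lambda\in\gamma_n$, the lamination $\lambda^\circ$ crosses every element of $\cF_n$ and has no isolated leaves. Therefore $\cO(\lambda^\circ,2\epsilon_\lambda)\subset\cQ_{n-1}\cap\cO_n(\cF_n)$ for some $\epsilon_\lambda>0$. By (G3) and compactness, finitely many of the sets $\cO(\lambda^\circ,\epsilon_\lambda)$ cover $\{\lambda^\circ\mid\lambda\in\gamma_n\}$. Let $\cQ_n$ be their union.

Rescale the paths to have norm one. A subsequence converges in the Hausdorff topology on compact subsets of $\ML$ to a connected set $K$ containing the rescaled endpoints. Let $\mu\in K$. Along a subsequence, $\mu$ is the limit of points $\lambda_n\in\gamma_n$ for which $\lambda_n^\circ$ converges to some $\nu\in\cL$. Then $\nu\in\cO_n(\cF_n)$ for all $n$.

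In particular, $\nu$ crosses each curve in infinitely many points. An accumulation point of these crossings is a crossing with a leaf which is not isolated, and hence with a minimal sublamination of $\nu$. Thus the union of the minimal sublaminations of $\nu$ crosses every curve, so it is an ending lamination $\xi$. If some $\rho\in\cF$ did not cross $\xi$, then each leaf of $\rho$ would cross each of the finitely many diagonals in $\nu-\xi$ at most once. This is impossible, and so $\xi\in\cO_1(\cF)$.

Finally, a Hausdorff limit of the supports of the $\lambda_n$ contains both $\xi$ and the support of $\mu$. Hence $\mu\in\Delta(\xi)$. The supports of the points of $K$ form the required connected set.
\end{proof}

\section{Seamed laminations}

In this section and the next we fix a handlebody $V$ with boundary $S$. Let $\cM\subset\cL$ be the closure of the set of its meridians and put $W_V=W(\cM)$. This open cone is invariant under twists about meridians, and
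\[\EL-\Lambda(V)=\EL\cap\cO_1(\cM).\]
Our aim is to find large connected subsets of $W_V$.

A \emph{wave} for a multicurve $\alpha$ is an embedded geodesic arc which meets $\alpha$ exactly in its two endpoints, and does so from the same side of the same component. Let $P$ be a pants decomposition of $S$ consisting of meridians. A \emph{seam} is a simple arc joining two distinct boundary circles of one of its pairs of pants. For $\lambda\in\ML$ put
\[w(\lambda)=\tfrac12\min\bigl(\iota(\lambda,p_1)+\iota(\lambda,p_2)-\iota(\lambda,p_3)\bigr),\qquad U_P=\{w>0\},\]
where $(p_1,p_2,p_3)$ ranges over the ordered boundaries of the pairs of pants. A lamination $\lambda\in U_P$ meets each pair of pants in three families of parallel seams, each of mass at least $w(\lambda)$. In Dehn--Thurston coordinates for $P$, the set $U_P$ is the product of an open convex cone of intersection numbers with the space $\mathbb{R}^{3g-3}$ of twists.

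Let $\Gamma$ be the graph dual to $P$. Its fundamental group is the free group $\pi_1(V)$. A path transverse to $P$ determines an edge path in $\Gamma$, its \emph{itinerary}. For a simple geodesic, backtracking in the itinerary corresponds to a wave. Hence each meridian which is not in $P$ contains a wave, and closed leaves of laminations in $U_P$ are non-trivial in $\pi_1(V)$.

\begin{lemma}\label{crossall}
Every $\lambda\in U_P$ crosses every element of $\cM$. In particular, the filling points of $U_P$ belong to $W_V$.
\end{lemma}
\begin{proof}
The lamination $\lambda$ crosses the curves of $P$. Any other element of $\cM$ is a limit of meridians with waves in a fixed pair of pants, based at a fixed boundary circle. These waves cross a fixed seam of $\lambda$ joining the other two circles. The angles of crossing are bounded below, since a geodesic almost tangent to the seam follows it to its endpoints. So the limit crosses $\lambda$.
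\end{proof}

For $\lambda\in U_P\cap\cA\cap B_b$, the leaf $b$ may supply a seam which is missing from $\lambda^\circ$. Lemma \ref{crossall} then does not show that $\lambda\in W_V$. To control this situation we compare itineraries of leaves.

Let $\nu$ be a lamination all of whose half-leaves cross $P$. On the compact set of unit vectors tangent to $\nu$ at points of $P$, the geodesic flow defines a first return map $\Phi$. Any finite part of the itinerary of such a vector is unchanged under small perturbations of the vector, and $\Phi$ is continuous. We call two distinct such vectors \emph{twins} if their itineraries agree as sequences indexed by $\mathbb{Z}$. Twins are based at distinct points of one curve of $P$.

\begin{lemma}\label{apart}
Let $\lambda\in U_P$. Any subarc of $P$ which joins the base points of twins in $\lambda$ has $\lambda$-mass at least $w(\lambda)$.
\end{lemma}
\begin{proof}
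Lift the arc and the two leaves through its endpoints to $\mathbb{H}^2$. The lifted leaves are distinct, so they do not cross the same lifts of $P$ in both directions forever. In one direction they therefore enter a lifted pair of pants through a common line $A$ and leave it through different lines. Since the itineraries agree, the exit lines cover the same boundary circle of the pair of pants. Along $A$, lifts of the two families of seams alternate. Thus a complete family of the other type separates the two leaves, and all leaves of this family cross the lifted arc.
\end{proof}

The first half of the next proof is a form of Casson's criterion that a limit of meridians has a homoclinic leaf; compare \cite{CL85}.

\begin{lemma}\label{twins}
Let $\lambda\in U_P\cap\cA$ have a closed leaf $b$. If $\lambda\notin W_V$ then $\lambda^\circ$ contains twins.
\end{lemma}
\begin{proof}
There are meridians $m_k$ converging to a lamination $\nu$ which does not cross $\lambda^\circ$. The only curve which does not cross $\lambda^\circ$ is $b$, and $b$ is not a meridian. So the lengths of the $m_k$ tend to infinity. The description of the complement of $\lambda^\circ$ shows that every half-leaf of $\nu$ is asymptotic to a half-leaf of $\lambda^\circ$ or to $b$. In particular, it crosses $P$ infinitely often, and its itinerary is eventually reduced. Only finitely many leaves of $\nu$ are not leaves of $\lambda$.

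The itinerary of $m_k$ is a null-homotopic loop whose length tends to infinity. Given $L\geq1$, choose a shortest null-homotopic closed subpath of length at least $2L$. It is either a concatenation of two shorter null-homotopic loops, or of the form $eu\bar e$ for an edge $e$ and a null-homotopic loop $u$. Hence its length is at most $4L$. Letting $k\to\infty$, we find a leaf of $\nu$ whose itinerary contains a null-homotopic loop of length between $2L$ and $4L$. This is not a leaf of $\lambda$, so one leaf $h$ occurs for infinitely many $L$.

Lift the itinerary of $h$ to the tree $\tilde\Gamma$. Outside a finite piece it consists of two geodesic rays. These rays have infinitely many vertices in common, so they eventually coincide. Thus there are vectors $v,v'$ tangent to $h$ and pointing towards its two ends such that for all $n\geq0$, the vectors $\Phi^nv$ and $\Phi^nv'$ correspond to the same oriented edge of $\tilde\Gamma$.

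{\sl Case 1:} One end of $h$ is asymptotic to $b$.

No geodesic in the complementary annulus other than $b$ is asymptotic to $b$ at both ends. So the other end of $h$ is asymptotic to a half-leaf of $\lambda^\circ$, and this half-leaf has an eventually periodic itinerary. By minimality, all leaves of its component have periodic itineraries of the same period. There are finitely many such itineraries and uncountably many leaves, so there are twins.

{\sl Case 2:} Both ends of $h$ are asymptotic to $\lambda^\circ$.

If the distance between $\Phi^nv$ and $\Phi^nv'$ does not tend to zero, then a subsequence of these pairs converges to twins in $\lambda^\circ$. Suppose that it tends to zero, and let $\tilde h$ be a lift of $h$ to $\mathbb{H}^2$. There is a deck transformation $\sigma$ which for all large $n$ maps the lift of $\Phi^nv'$ on $\tilde h$ close to the lift of $\Phi^nv$ on $\tilde h$. It maps one endpoint of $\tilde h$ to the other, so $\sigma\neq1$. It fixes an edge of $\tilde\Gamma$, so its image in $\pi_1(V)$ is trivial.

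As $\lambda^\circ$ has neither closed nor isolated leaves, an ideal point is a vertex of at most one complementary region of its lift. Hence $\sigma$ preserves the region containing $\tilde h$ and is conjugate to a non-zero power of $b$. This is impossible, because $b$ has infinite order in $\pi_1(V)$.
\end{proof}

To rule out twins we approximate by curves which are not proper powers.

\begin{lemma}\label{nopower}
Let $b$ be a curve which is not a meridian and let $Y$ be a component of $S-b$. Let $c\subset Y$ be a curve which does not separate $Y$ and is not a meridian. There are curves $c_n\subset Y$ with $\frac1nc_n\to c$ in $\ML$ which are not proper powers in $\pi_1(V)$ and whose cyclically reduced lengths in $\pi_1(V)$ tend to infinity.
\end{lemma}
\begin{proof}
Choose a base point on $c$. The group $\pi_1(Y)$ is generated by $c$ and the simple loops which cross $c$ exactly once, at the base point. Indeed, if $a_0$ is one such loop, then the fundamental group of $Y$ cut along $c\cup a_0$ is generated by simple loops $u$ for which $ua_0$ is again such a loop.

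We claim that one of these loops $a$ does not commute with $c$ in $\pi_1(V)$. Otherwise the image of $\pi_1(Y)$ lies in a maximal cyclic subgroup $C$. If $b$ is separating, then it is a product of commutators in $\pi_1(Y)$ and hence a meridian. If $b$ is non-separating, then $\pi_1(S)$ is generated by $\pi_1(Y)$ and an element which conjugates one boundary class of $Y$ to the other. Since $C$ is malnormal and $b$ is non-trivial in $\pi_1(V)$, this forces $\pi_1(V)=C$. Both conclusions are false, which proves the claim.

The loops $c^na$ represent curves $c_n=T_c^{\pm n}a$, and $\frac1nc_n\to c$. Write $|\cdot|$ for translation length in $\tilde\Gamma$. The axes of $c$ and $aca^{-1}$ have bounded intersection. Therefore $|c^na|=n|c|+O(1)$, and the axis of $c^na$ shares a segment of length $n|c|-O(1)$ with the axis of $c$. If $c^na=u^p$ with $p\geq2$ and $n$ is large, then this segment is longer than $|u|+|c|$. As the action on $\tilde\Gamma$ is free, $u$ commutes with $c$. Then so does $a$, a contradiction.
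\end{proof}

We recall three facts from dimension theory \cite[Chapters III and IV]{HW41}. A subset of $\mathbb{R}^{N-1}$ with empty interior has dimension at most $N-2$. A countable union of closed sets of dimension at most $N-2$ has dimension at most $N-2$. A set of this dimension does not disconnect a connected open subset of $\mathbb{R}^N$.

\begin{proposition}\label{codim}
The set $U_P-W_V$ has topological dimension at most $N-2$. Consequently $O\cap W_V$ is non-empty and connected for every non-empty connected open set $O\subset U_P$.
\end{proposition}
\begin{proof}
By Lemma \ref{crossall}, the set $U_P-W_V$ is the union of the countably many relatively closed sets $(U_P\cap B_b)-W_V$. Each $B_b\cup\{0\}$ is a half-space of dimension $N-1$. So it suffices to show that $W_V\cap B_b$ is dense in $U_P\cap B_b$.

Let $Y_i$ be the one or two components of $S-b$. They have positive genus, so weighted non-separating curves are dense among the measured laminations of $Y_i$. It is therefore enough to approximate points of $U_P$ of the form
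\[\lambda=tb+\sum_i\epsilon_ic_i\qquad(t,\epsilon_i>0),\]
with one non-separating curve $c_i$ in each $Y_i$. None of the curves $b,c_i$ is a meridian. By Lemma \ref{nopower} and continuity of $w$, after a further approximation we may assume the following.
\begin{enumerate}
\item $\epsilon_i<w(\lambda)$.
\item No $c_i$ is a proper power in $\pi_1(V)$, and if there are two of them then $c_1$ is not conjugate to $c_2^{\pm1}$.
\end{enumerate}
No non-trivial element of a free group is conjugate to its inverse, so (2) implies that $\bigcup_ic_i$ contains no twins.

Let $\eta_i$ be a minimal measured lamination which fills $Y_i$, and put
\[\lambda_k=tb+\sum_i\frac{\epsilon_i}{k\,\iota(\eta_i,c_i)}\,T_{c_i}^k\eta_i.\]
Then $\lambda_k\in\cA\cap B_b$ and $\lambda_k\to\lambda$. We show that $\lambda_k\in W_V$ for large $k$. If not, then by Lemma \ref{twins} we can pass to a subsequence for which $\lambda_k^\circ$ contains twins $v_k,v_k'$. We may assume that $\lambda_k^\circ\to\nu$, $v_k\to v$ and $v_k'\to v'$.

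The $c_i$ are the only minimal sublaminations of $\nu$. Namely, $\nu$ contains the $c_i$ and avoids a collar of $b$, so any other minimal sublamination $\rho$ lies in some $Y_i-c_i$ and is crossed by $\eta_i$. In $\mathbb{H}^2$, a leaf of $\rho$ then separates two lifts of $c_i$ which are consecutively crossed by a leaf of $\eta_i$. For every $k$, the same two lifts are crossed by a leaf of $T_{c_i}^k\eta_i$. They have no endpoint in common with the leaf of $\rho$, so in the limit $\nu$ crosses $\rho$. This is absurd.

Thus every half-leaf of $\nu$ is asymptotic to some $c_i$. The vectors $v,v'$ have the same itinerary. As $n\to\infty$ through the multiples of a common period of the $c_i$, the vectors $\Phi^nv,\Phi^nv'$ converge to vectors tangent to $\bigcup_ic_i$ with the same itinerary. These limits are not twins, so they are equal. Let $I\subset P$ be a closed arc which contains their base point in its interior and meets $\lambda$ nowhere else. For a suitable $n$ and all large $k$, the twins $\Phi^nv_k,\Phi^nv_k'$ are based in $I$. Lemma \ref{apart} gives $\lambda_k(I)\geq w(\lambda_k)$. In the limit we get $\epsilon_i\geq w(\lambda)$ for some $i$, contrary to (1).
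\end{proof}

A \emph{cut system} is a collection of $g$ disjoint meridians with connected complement. Every curve disjoint from a cut system is a meridian.

\begin{corollary}\label{connected}
The open set $Z=W_V\cap\bigcup_PU_P$, where $P$ ranges over all pants decompositions by meridians, is connected. It is invariant under twists about meridians.
\end{corollary}
\begin{proof}
Invariance is clear. Each $P$ contains a cut system. By disc surgery, any two cut systems are joined by a sequence in which consecutive ones are disjoint, and hence lie in a common $P$. Two pants decompositions containing the same cut system are related by elementary moves in four-holed spheres in its complement \cite{HT80}. By Proposition \ref{codim} it remains to show that $U_P\cap U_{P'}\neq\emptyset$ if $P,P'$ differ by one such move.

Join the boundary circles of the four-holed sphere by six disjoint arcs, arranged like the edges of a tetrahedron, so that each of the two exchanged curves crosses four of them. Double these arcs, and complete them to a multicurve with two seams of each type in every other pair of pants. This multicurve meets the exchanged curves $8$ times and the other curves of $P$ exactly $6$ times. It lies in $U_P\cap U_{P'}$.
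\end{proof}

\section{Limit sets do not separate}

We now prove Theorem \ref{nonsep}. Given a lamination close to a point $\zeta\in\Lambda(V)$, we find a meridian close to $\zeta$ and connect the lamination to its images under high powers of the twist about this meridian. The meridian comes from a cut system $\alpha$ which is \emph{minimal} for a measured lamination $\lambda$, meaning that it minimizes $\iota(\lambda,\alpha)$ among all cut systems. Every weighted curve has a minimal cut system.

The first two lemmas are classical surgery arguments; compare \cite{M86,St92}.

\begin{lemma}\label{wave}
Let $\lambda\in\ML$ cross every meridian and let $\alpha$ be minimal for $\lambda$. Then every wave for $\alpha$ crosses $\lambda$.
\end{lemma}
\begin{proof}
Let $\omega$ be a wave at the component $\alpha_1$ which does not cross $\lambda$. Its unions with the two subarcs of $\alpha_1$ determine curves $\alpha',\alpha''$. They are essential since geodesics form no bigons, and they can be made disjoint from $\alpha$, so they are meridians. We have
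\[\iota(\lambda,\alpha')+\iota(\lambda,\alpha'')\leq\iota(\lambda,\alpha_1),\]
and both summands are positive. One of $\alpha',\alpha''$ separates the two copies of $\alpha_1$ in the planar surface $S-\alpha$. Replacing $\alpha_1$ by this curve gives a cut system with smaller intersection number, a contradiction.
\end{proof}

\begin{lemma}\label{extend}
Let $a$ be a curve which crosses every meridian and let $\alpha$ be minimal for $a$. Then $a\in\overline{U_P}$ for some pants decomposition $P\supset\alpha$.
\end{lemma}
\begin{proof}
By Lemma \ref{wave}, each arc of $a$ in $S-\alpha$ joins distinct boundary circles. We add curves to $\alpha$ one at a time, keeping this property.

Let $Y$ be a complementary component with at least four boundary circles. It is planar, and $a$ meets each of these circles. Collapsing the circles to points turns $a\cap Y$ into a graph in the two-sphere without loops and without isolated vertices. Call a cycle of two edges essential if there are vertices on both of its sides. Some edge $e$ lies in no essential cycle. Indeed, if essential cycles exist, choose a disc bounded by one of them with the fewest interior vertices, and let $e$ be incident to one of these vertices.

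The edges with the same endpoints as $e$ cut the sphere into regions, only one of which contains vertices. The boundary of a small neighborhood of the complement of that region is a curve which cuts a pair of pants off $Y$. On both of its sides, each arc of $a$ joins distinct boundary circles.

We end with a pants decomposition $P$ which cuts $a$ into seams. The intersection numbers of $a$ with $P$ are positive and satisfy the weak triangle inequalities. Adding the same small positive number to each of them gives a point of $U_P$.
\end{proof}

\begin{lemma}\label{nominimum}
If $\zeta\in\Lambda(V)$ and $\mu\in\Delta(\zeta)$, then no cut system is minimal for $\mu$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a cut system and let $m_k$ be meridians converging to a lamination $\nu\supset\zeta$. For large $k$ the meridian $m_k$ crosses $\alpha$, and hence contains a wave for $\alpha$. Every half-leaf of $\nu$ crosses $\alpha$, so these waves have bounded length. As $\nu$ has no closed leaves, a subsequence converges to a wave in a leaf of $\nu$. This wave does not cross $\mu$, and Lemma \ref{wave} applies.
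\end{proof}

We need two more known facts. The first concerns twisting. For $\lambda\in U_P$ and a curve $q$ of $P$, let $\lambda(s)\in U_P$ be obtained by adding $s\in\mathbb{R}$ to the twist coordinate at $q$. This line contains the points $T_q^j\lambda$, and $\iota(\lambda(s),q)$ is constant. Moreover,
\begin{equation}\label{convex}
s\mapsto\Vert\lambda(s)\Vert\quad\text{is convex.}
\end{equation}
Indeed, for an integral multicurve $\lambda$ and any curve $x$, the function $\iota(\lambda(s),x)$ is convex in $s\in\mathbb{Z}$ by a theorem of Luo \cite[Theorem 2]{L99}. Homogeneity and continuity give (\ref{convex}).

The second fact concerns the nested disc surgeries of Masur and Minsky \cite{MM04}.

\begin{lemma}\label{surgery}
Any two meridians $m,m'$ are joined by a path of meridians in $\CG$ which stays uniformly close to a geodesic between $m$ and $m'$.
\end{lemma}
\begin{proof}
We may assume that $m,m'$ cross. An outermost arc of intersection in a disc bounded by $m'$ gives a meridian $m_1$, disjoint from $m$, which is the union of an arc $J_1\subset m$ and an arc of $m'$. After a small isotopy, $m_1$ meets $m'$ only in the interior of $J_1$. Repeat the surgery with $m_1$, keeping the subarc $J_2$ contained in $J_1$, and continue until a meridian disjoint from $m'$ is reached.

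Each curve in this path is a bicorn, that is, a union of one arc of $m$ and one arc of $m'$. By \cite[Section 2]{PS17}, the sets of bicorns satisfy the hypotheses of \cite[Proposition 3.1]{Bo14}. They are therefore at uniformly bounded Hausdorff distance from geodesics.
\end{proof}

\begin{proposition}\label{local}
Let $O\subset\EL$ be an open neighborhood of a point $\zeta\in\Lambda(V)$. Then $O-\Lambda(V)\neq\emptyset$, and $\zeta$ has a neighborhood $O'$ such that $O'-\Lambda(V)$ lies in one component of $O-\Lambda(V)$.
\end{proposition}
\begin{proof}
Let $\cF$ be the closure of $\EL-O$ in $\cL$. The lamination $\zeta$ crosses each element of $\cF$, so $\Omega=W(\cF)$ is an open cone containing $\Delta(\zeta)$. We have
\[W(\cF\cup\cM)=\Omega\cap W_V,\qquad\EL\cap\cO_1(\cF\cup\cM)\subset O-\Lambda(V).\]
By Proposition \ref{continuum} and density of filling laminations, it suffices to find a non-empty component $U$ of $\Omega\cap W_V$ which contains all measures on the laminations in $\EL-\Lambda(V)$ sufficiently close to $\zeta$.

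{\sl Step 1: Construction of $U$.}

Call a meridian $m$ \emph{deep} if $B_m\subset\Omega$. All meridians sufficiently close to $\zeta$ are deep. Namely, if $m_n\to\zeta$, then points of norm one in $B_{m_n}$ accumulate only in $\Delta(\zeta)$ by continuity of $\iota$.

Let $m$ be deep, let $m'\neq m$ be a meridian disjoint from $m$, and let $K\subset Z$ be compact. By Lemma \ref{crossall}, the functions $\iota(\cdot,m)$ and $\iota(\cdot,m')$ have a positive lower bound on $K$. Using twist coordinates at $m,m'$, we see that the norm tends to infinity uniformly on $T_m^jT_{m'}^kK$ as $|j|+|k|\to\infty$. The intersection number with $m$ stays bounded. So these sets accumulate projectively only in $B_m$, and
\[T_m^jT_{m'}^kK\subset\Omega\cap W_V\quad\text{if $|j|+|k|$ is large.}\]

Let $\lambda,\lambda'\in Z$. By Corollary \ref{connected} we may choose $K$ connected and containing $\lambda,\lambda',T_m\lambda,T_{m'}\lambda$. The complement of a large square in the grid $\mathbb{Z}^2$ is connected, so all but finitely many of the sets $T_m^jT_{m'}^kK$ lie in one component of $\Omega\cap W_V$. It follows that for large $|j|$ the points $T_m^j\lambda$ lie in a component $U(m)$ which depends neither on $\lambda\in Z$ nor on the sign of $j$. It also follows that $U(m)=U(m')$ if $m'$ is deep as well.

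By Lemma \ref{surgery} and hyperbolicity of $\CG$, two meridians sufficiently close to $\zeta$ are joined by a path of deep meridians. Hence $U(m)$ is the same component $U$ for all meridians $m$ sufficiently close to $\zeta$. Such meridians exist since $\zeta\in\Lambda(V)$.

{\sl Step 2: Laminations near $\zeta$ lie in $U$.}

Suppose otherwise. Then there are filling $\lambda_n\in\Omega\cap W_V$ of norm one which converge to some $\mu\in\Delta(\zeta)$ and lie in components $U_n\neq U$. Approximate $\lambda_n$ by a weighted curve $a_n\in U_n$ of norm one so that $a_n\to\mu$. By (G3) and robustness of $\cO_1(\cM)$ we may assume that $a_n$ crosses every meridian.

Let $\alpha_n$ be minimal for $a_n$. If a cut system occurred infinitely often, it would be minimal for $\mu$, contrary to Lemma \ref{nominimum}. So there are components $q_n$ of $\alpha_n$ with $\Vert q_n\Vert\to\infty$. Comparison with a fixed cut system gives $\iota(a_n,q_n)\leq C$ for a constant $C>0$. Therefore $q_n/\Vert q_n\Vert$ accumulates only in $\Delta(\zeta)$. Thus $q_n\to\zeta$, and $U(q_n)=U$ for large $n$.

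By Lemma \ref{extend} there are a pants decomposition $P_n\supset\alpha_n$ and a point $\mu_n\in U_n\cap U_{P_n}$ of norm one with $\iota(\mu_n,q_n)\leq2C$. Twist $\mu_n$ along $q_n$. By (\ref{convex}) we have $\Vert\mu_n(s)\Vert\geq1$ on at least one of the half-lines $s\geq0$, $s\leq0$. On this half-line
\[\iota\Bigl(\frac{\mu_n(s)}{\Vert\mu_n(s)\Vert},\frac{q_n}{\Vert q_n\Vert}\Bigr)\leq\frac{2C}{\Vert q_n\Vert}.\]
Hence as $n\to\infty$, the half-lines accumulate projectively only in $\Delta(\zeta)$. For large $n$ the entire half-line lies in a component $Q$ of $\Omega\cap U_{P_n}$.

By Proposition \ref{codim} the set $Q\cap W_V$ is connected. It contains $\mu_n$, and by invariance of $W_V$ it contains $T_{q_n}^j\mu_n$ for all $j$ of one sign. Since $\mu_n\in Z$, these points lie in $U(q_n)=U$ for large $|j|$. Thus $U_n=U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsep}]
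By Proposition \ref{local} the closed set $\Lambda(V)$ is nowhere dense. Each point of $O$ has a neighborhood which meets exactly one component of $O-\Lambda(V)$. For points of $\Lambda(V)$ this is the proposition, and for the other points it follows from (G1). This component is a locally constant function on the connected set $O$, so it is constant.
\end{proof}

\begin{corollary}\label{baire}
The set $\cE$ is dense in $\EL$, path connected and locally path connected.
\end{corollary}
\begin{proof}
As a Gromov boundary, $\EL$ is complete in a visual metric, so $\cE$ is dense by Baire's theorem. By (G1) it suffices to show that $O\cap\cE$ is path connected for every connected open set $O\subset\EL$.

Let $\xi,\xi'\in O\cap\cE$. With the uniform metric, the paths in $O$ from $\xi$ to $\xi'$ form a non-empty open subset of a complete metric space. For each $V$, the paths avoiding $\Lambda(V)$ form an open subset. This subset is also dense. To see this, subdivide a given path into pieces lying in small connected open sets $O_j\subset O$. Replace the subdivision points by points of $(O_j\cap O_{j+1})-\Lambda(V)$, and join consecutive points in $O_j-\Lambda(V)$. This is possible by Theorem \ref{nonsep} and (G1). By Baire's theorem, some path avoids all the sets $\Lambda(V)$.
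\end{proof}

\section{Quasi-isometries of electrified curve graphs}

In this final section we prove Theorem \ref{general} and apply it to the compression body graph.

Let $X$ be an electrified curve graph whose boundary is connected and has more than one point, and let $k$ be as in Definition \ref{electrification}. Unless stated otherwise, the distance $d$, closed balls $B(x,R)$ and Gromov products $(y|z)_x$ refer to $X$. All constants may depend on $X$. Equip $G=\Mod(S)$ with a word metric.

\begin{lemma}\label{oneend}
For every $R$ there is $R^+\geq R$ such that for each vertex $x$, any two vertices outside $B(x,R^+)$ are joined by a path outside $B(x,R)$. In particular, $X$ has one end.
\end{lemma}
\begin{proof}
All vertices sufficiently close to a given point of $\partial X$ lie in one component of $X-B(x,R)$. This component is a locally constant function on $\partial X$, and hence is constant. Since $G$ acts coboundedly and $\partial X$ has two points, each vertex $y$ lies on a uniform quasi-geodesic line. By hyperbolicity, one of the two half-lines starting at $y$ avoids $B(x,d(x,y)-C)$, where $C$ only depends on $X$. So $R^+=R+C$ has the required property.
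\end{proof}

For an essential subsurface $Y$ other than a pair of pants, let $\pi_Y$ be the subsurface projection to the curve graph of $Y$, and let $d_Y$ be the distance between projections. Annuli and $Y=S$ are allowed. Fix a complete clean marking $\mu_0$ and a base curve $o$ of $\mu_0$. We use the following results.
\begin{enumerate}
\item[(M1)] There is $M>0$ such that if all vertices of a geodesic in $\CG$ have non-empty projection to a proper subsurface $Y$, then the projection of the geodesic has diameter at most $M$ \cite[Theorem 3.1]{MM00}.
\item[(M2)] A bound on $d_Y(\phi\mu_0,\psi\mu_0)$ for all $Y$ gives a bound on the distance between $\phi$ and $\psi$ in $G$ \cite[Theorem 6.12]{MM00}.
\item[(M3)] There is $\kappa>0$ such that for any three markings there is $\phi\in G$ with the following property. For each $Y$, the set $\pi_Y(\phi\mu_0)$ is within distance $\kappa$ of all sides of a geodesic triangle spanned by the projections of the markings \cite{BM11}.
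\end{enumerate}
A \emph{center} of a triple of curves is an element $\phi$ as in (M3), for some choice of markings containing these curves in their bases. This notion is $G$-equivariant.

A \emph{$D$-tripod at $x$} is a triple of vertices $(y_1,y_2,y_3)$ with $(y_i|y_j)_x\leq D$ for $i\neq j$. If $\phi$ is a center of any triple, then by Definition \ref{electrification} the point $\phi o$ is uniformly close to all sides of the corresponding triangle in $X$. So for a $D$-tripod at $x$ we have
\begin{equation}\label{near}
d(\phi o,x)\leq r(D)
\end{equation}
for a number $r(D)$ only depending on $D$.

\begin{lemma}\label{close}
For every $D$ there is $R_0(D)$ with the following property. If two $D$-tripods at $x$ lie on one edge path of length at most $L$ which avoids $B(x,R_0(D))$, then the distance in $G$ between any of their centers is bounded in terms of $D$ and $L$.
\end{lemma}
\begin{proof}
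Let $(y_i)$, $(y_i')$ be the tripods, with centers $\phi,\phi'$. Replace each edge of the path by a geodesic of $\CG$ with the same endpoints, and call these geodesics the \emph{pieces}. They avoid $B(x,R_0-k-1)$. By (M2) it suffices to bound $d_Y(\phi\mu_0,\phi'\mu_0)$ for every $Y$. If $Y\neq S$, let $c$ be a boundary curve of $Y$.

{\sl Case 1:} $Y=S$.

By (\ref{near}), a geodesic $\sigma$ of $\CG$ from $\phi o$ to $\phi'o$ lies in a ball of $X$ about $x$ whose radius only depends on $D$. Distances in $\CG$ are not smaller than in $X$. So if $R_0$ is large, each piece is far from $\sigma$ in $\CG$, and its nearest point projection to $\sigma$ in $\CG$ has uniformly bounded diameter. Since $\phi o$ is close to a geodesic of $\CG$ from $y_1$ to $y_2$, one of $y_1,y_2$ projects uniformly close to $\phi o$. Likewise, one of $y_1',y_2'$ projects uniformly close to $\phi'o$. Hence the length of $\sigma$ is bounded in terms of $L$.

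{\sl Case 2:} $Y\neq S$ and $d(x,c)\leq D+2k+2$.

If $R_0$ is large, then all vertices of all pieces cross $c$. By (M1) the projections to $Y$ of the six curves have diameter at most $LM$. The bound follows from (M3).

{\sl Case 3:} $Y\neq S$ and $d(x,c)>D+2k+2$.

Join $x$ to each $y_i$ by a geodesic of $\CG$. If such a geodesic has a vertex with empty projection to $Y$, then $c$ is within distance $k+1$ of a geodesic of $X$ from $x$ to $y_i$. If this happened for two indices $i\neq j$, we would have $(y_i|y_j)_x\geq d(x,c)-2k-2>D$. So by (M1), $d_Y(x,y_i)\leq M$ for two indices $i$. Then $\pi_Y(\phi\mu_0)$ is uniformly close to $\pi_Y(x)$, and the same is true for $\phi'$.
\end{proof}

The following converse says that a tripod with a short detour can be connected to a standard position determined by its center.

\begin{lemma}\label{standard}
For all $D,R$ there is $R_1=R_1(D,R)$ such that for every vertex $z_0\notin B(o,R_1)$ and every $L$ there is $L'$ with the following property. Let $(y_1,y_2,y_3)$ be a $D$-tripod at $x$ with center $\phi$, lying on a path of length at most $L$ which avoids $B(x,R_1)$. Then $y_1$ is joined to $\phi z_0$ by a path of length at most $L'$ which avoids $B(x,R)$.
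\end{lemma}
\begin{proof}
By equivariance assume that $\phi=1$. Then $d(o,x)\leq r=r(D)$. Let $C$ be a large constant only depending on $X$. Choose an integer $R_2>D+(R+r)^++r+C$ and put $R_1=\max\{R_2+1,R_0(R_2+1)\}$.

Along the path from $y_1$ to $y_2$, the function $(\cdot|y_1)_x$ changes by at most one at each step. It starts above $R_1$ and ends at or below $D$. So there is a vertex $z$ on the path with $R_2\leq(z|y_1)_x\leq R_2+1$. Hyperbolicity gives $(z|y_2)_x\leq D+C$. Thus $(y_1,y_2,z)$ is an $(R_2+1)$-tripod at $x$. By Lemma \ref{close}, a center $\psi$ of this tripod belongs to a finite subset of $G$ which only depends on $D,R,L$.

Let $u$ be the vertex at distance $R_2$ from $x$ on a geodesic from $x$ to $y_1$. Its distance to each side of the triangle $(y_1,y_2,z)$ is bounded in terms of $X$ alone, so $d(u,\psi o)\leq C$. Also $d(x,y_1)\leq D+d(y_1,y_2)\leq D+L$. Hence $y_1$ is joined to $\psi o$, by way of $u$, by a path of length at most $D+L+C$ outside $B(x,R)$.

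Both $\psi o$ and $z_0$ lie outside $B(o,(R+r)^+)$. By Lemma \ref{oneend} they are joined by a path outside $B(o,R+r)\supset B(x,R)$. As there are only finitely many possibilities for $\psi$, the length of this path can be bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $f:X\to X'$ be a quasi-isometry with quasi-inverse $\bar f$, both taking vertices to vertices. Objects belonging to $X'$ carry a prime. The image of an edge path is made into an edge path by inserting geodesics between the images of consecutive vertices. We construct a quasi-isometry $G\to G'$. Each constant below is chosen large enough to work also with the roles of $X$ and $X'$ exchanged.

Since $\partial X$ has three points, there is $D_0$ such that $X$ contains $D_0$-tripods at $o$ whose vertices are arbitrarily far from $o$. Let $\tau$ and $\tau'$ be $D_0$-tripods at $o$ and $o'$, to be specified in a moment. For $\phi\in G$ let $F(\phi)\in G'$ be a center of $f(\phi\tau)$. For $\phi'\in G'$ let $\bar F(\phi')\in G$ be a center of $\bar f(\phi'\tau')$.

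Quasi-isometries of hyperbolic spaces coarsely preserve Gromov products. So there is $D\geq D_0$ such that $f(\phi\tau)$ and $f(\phi s\tau)$ are $D$-tripods at $f(\phi o)$, for all $\phi\in G$ and all generators $s$. By (\ref{near}),
\begin{equation}\label{shadow}
d(F(\phi)o',f(\phi o))\leq r(D).
\end{equation}
Consequently there is $D_1\geq D$ such that $\bar f(F(\phi)\tau')$ is a $D_1$-tripod at $\phi o$. The numbers $D,D_1$ do not depend on the choice of $\tau,\tau'$.

Choose $R$ so large that $\bar f$ maps paths outside $B(f(\phi o),R)$ to paths outside $B(\phi o,R_0(D_1)+K)$, where $K$ bounds the distance from $\bar ff$ to the identity. Let $R_1\geq\max\{R_1(D,R),R_0(D),R+r(D)\}$. By Lemma \ref{oneend} we can now choose $\tau$ so far from $o$ that $\tau$ and all the $s\tau$ lie on one finite path $\gamma$ with the following properties: $\gamma$ avoids $B(o,R_1)$, and $f(\phi\gamma)$ avoids $B(f(\phi o),R_1)$ for all $\phi$. Choose $\tau'$ and $\gamma'$ in the same way.

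The paths $f(\phi\gamma)$ have uniformly bounded length. By Lemma \ref{close}, the distance between $F(\phi)$ and $F(\phi s)$ is uniformly bounded. Thus $F$ is Lipschitz, and so is $\bar F$.

Apply Lemma \ref{standard} to the tripod $f(\phi\tau)$, with $z_0$ a vertex of $\tau'$. Combining the resulting path with $f(\phi\gamma)$ and $F(\phi)\gamma'$, we obtain a path of uniformly bounded length outside $B(f(\phi o),R)$ which contains $f(\phi\tau)$ and $F(\phi)\tau'$. Apply $\bar f$, and add short detours from $\bar ff(\phi\tau)$ to $\phi\tau$. This gives a path of uniformly bounded length outside $B(\phi o,R_0(D_1))$ which contains the $D_1$-tripods $\phi\tau$ and $\bar f(F(\phi)\tau')$. If $\phi_0$ is a center of $\tau$, then Lemma \ref{close} shows that $\bar FF(\phi)$ is uniformly close to $\phi\phi_0$, and hence to $\phi$. By symmetry $F\bar F$ is close to the identity as well. So $F$ is a quasi-isometry.

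The maximal dimension of a quasi-flat in $G$ is $3g-3$ \cite{BM08}, so we may identify $S'$ with $S$. By \cite[Theorem 1.1]{BKMM12}, every quasi-isometry of $G$ is at bounded distance from left multiplication by an element of $G$, with a bound only depending on the genus and the quasi-isometry constants. Let $\psi$ be this element for $F$. By (\ref{shadow}), $f(\phi o)$ is uniformly close to $\psi\phi o$ for all $\phi$. The orbit $Go$ is coarsely dense, so $f$ is at bounded distance from $\psi$. The constants, the tripods and the paths $\gamma,\gamma'$ depended on $f$ only through its quasi-isometry constants.
\end{proof}

It remains to apply these results to $\CB(S)$. Let $\hat\CG$ be obtained from $\CG$ by joining two curves whenever they are meridians of a common handlebody. Disjoint curves always have this property.

Associating to a curve $c$ the compression body obtained by attaching one two-handle along $c$ defines an equivariant quasi-isometry $\hat\CG\to\CB(S)$. Namely, this map is $2$-Lipschitz, and every vertex of $\CB(S)$ is within distance one of the image of each of its meridians. Choosing a meridian gives a Lipschitz quasi-inverse, since adjacent compression bodies lie in a common handlebody.

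Sets of meridians are uniformly quasi-convex in $\CG$ \cite[Theorem 1.1]{MM04}. Coning off uniformly quasi-convex sets preserves hyperbolicity and keeps geodesics uniformly Hausdorff close to geodesics \cite{KR14}. So $\hat\CG$ is an electrified curve graph.

\begin{proof}[Proof of Theorem \ref{boundary}]
By \cite[Theorem 3.2]{DT17}, the boundary of $\hat\CG$ is equivariantly homeomorphic to the subspace of $\partial\CG$ consisting of the endpoints of rays which are unbounded in $\hat\CG$. By the stability theorem of Maher and Schleimer \cite{MS21}, a ray is bounded in $\hat\CG$ if and only if its endpoint belongs to some $\Lambda(V)$. Thus $\partial\hat\CG=\cE$. The theorem follows from Corollary \ref{baire}, Lemma \ref{oneend} and the fact that the boundary of a quasi-tree is totally disconnected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The set $\cE$ is connected and dense in $\EL$. Hence Theorem \ref{general} applies to $\hat\CG(S)$ and $\hat\CG(S')$.
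\end{proof}

\begin{corollary}
The natural homomorphism from $\Mod(S)$ to the quasi-isometry group of $\CB(S)$ is surjective. Its kernel is trivial for $g\geq3$ and is generated by the hyperelliptic involution for $g=2$. The graph $\CB(S)$ is not quasi-isometric to the curve graph of a closed oriented surface.
\end{corollary}
\begin{proof}
Surjectivity is Theorem \ref{rigid}. An element of the kernel fixes $\cE$ pointwise, and by density it fixes $\EL$ pointwise. Uniquely ergodic filling laminations are dense among projective measured laminations, so it fixes every curve. The only such mapping classes are the identity and the hyperelliptic involution in genus two.

The curve graph of the torus is a quasi-tree. In higher genus, Theorem \ref{general} applies to the curve graph by (G1). If it were quasi-isometric to $\hat\CG(S)$, then the surfaces would agree and the identity $\CG(S)\to\hat\CG(S)$ would be a quasi-isometry. But the set of meridians of a handlebody has diameter one in $\hat\CG(S)$, and it is unbounded in $\CG(S)$ because it is invariant under a pseudo-Anosov mapping class \cite{FL80}.
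\end{proof}

\end{document}
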